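\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\tRe}{\operatorname{Re}}
\newcommand{\tIm}{\operatorname{Im}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\one}{\mathbf 1_{\mathcal G}}
\newcommand{\hf}{\tfrac12}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\bt}{\mathbf t}

\begin{document}

\title{Moments of every order of Dirichlet $L$-functions with short averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming GRH, we obtain asymptotic formulae for moments of arbitrarily high order of Dirichlet $L$-functions to a single prime modulus $q$. The moments consist of a fourth power at one point, which may be the central point, and any number of squares, each averaged over its own interval of the critical line. The intervals must be separated, but their lengths and separations may be as small as $(\log q)^{-1+o(1)}$. We prove the same result for the Riemann zeta function on RH. The main terms are those predicted by the moment conjectures.
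\end{abstract}

\maketitle

\section{Introduction}

The moment conjectures of Keating and Snaith \cite{KS} and of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} predict the mean value of a product of any number of values of an $L$-function over a family. For the Riemann zeta function, the second and fourth moments were evaluated by Hardy and Littlewood and by Ingham. For Dirichlet $L$-functions to one modulus, the fourth moment is due to Heath-Brown \cite{HB}, with improvements by Soundararajan \cite{S1} and Young \cite{Y}.

Higher moments have been reached by enlarging the family. Averaging over the modulus and over a short piece of the critical line, Conrey, Iwaniec and Soundararajan \cite{CIS} evaluated the sixth moment, and Chandee and Li \cite{CL} evaluated the eighth on GRH. Chandee, Li, Matom\"aki and Radziwi\l\l{} removed GRH from the latter result \cite{CLMR8} and the short average from the former \cite{CLMR6}. In the eighth moment the Dirichlet polynomials involved are as long as the family is large. These methods stop there, even on GRH.

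For moments of arbitrary order, GRH gives upper bounds of the conjectured size, by the work of Soundararajan \cite{S2} and Harper \cite{H1}. Such bounds were extended to products of values at several points by Chandee \cite{Ch}, Munsch \cite{Mu}, Ng, Shen and Wong \cite{NSW}, Curran \cite{Cu} and Szab\'o \cite{Sz}. They lose at least a constant factor. Asymptotic formulae are known for a product of two squares; see Kovaleva \cite{Ko} and the references there.

In this paper we show that the restriction on the order disappears when each factor $|L|^2$ has a short average of its own. No average over the modulus is then needed.

Fix $m\ge1$ and $k\in\{0,1,2\}$. Put $k_0=k$ and $k_1=\dots=k_m=1$. For $\bt=(t_0,\dots,t_m)$ and a prime $q$, let
$$
\mathcal M(\bt)=\frac1{q-2}\ \sumstar_{\chi\bmod q}\ \prod_{j=0}^m|L(\hf+it_j,\chi)|^{2k_j},
$$
where the sum is over primitive characters. Suppose that the $t_j$ are bounded and that $|t_j-t_l|\log q\to\infty$ for $j\ne l$. The leading term of the conjecture in \cite{CFKRS} is then $c_k\Sg(\bt)(\log q)^{k^2+m}$. Here $c_0=c_1=1$, $c_2=1/12$, and
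$$
\Sg(\bt)=\prod_pA_p(\bt)\prod_{0\le j<l\le m}|\zeta(1+it_j-it_l)|^{2k_jk_l},
$$
with
$$
A_p(\bt)=\prod_{j,l=0}^m\Big(1-\frac1{p^{1+it_j-it_l}}\Big)^{k_jk_l}\int_0^1\prod_{j=0}^m\Big|1-\frac{e(\theta)}{p^{1/2+it_j}}\Big|^{-2k_j}d\theta=1+O(p^{-2}).
$$

Fix $B\ge1$. We say that a point $t_0$ and intervals $I_1,\dots,I_m$ in $[-B,B]$ are \emph{$h$-separated} if each interval has length at least $h$, and any two of the sets $\{t_0\},I_1,\dots,I_m$ are at distance at least $h$. When $k=0$ the point $t_0$ is ignored. We write $\mathbf I=I_1\times\dots\times I_m$ and $d\bt=dt_1\cdots dt_m$.

\begin{thm}\label{thm:main}
Assume GRH, and let
$$
h=\frac{\exp\big((\log\log\log q)^3\big)}{\log q}.
$$
As $q\to\infty$ through primes, uniformly for $h$-separated $t_0,I_1,\dots,I_m$, we have
\begin{equation}\label{eq:main}
\frac1{q-2}\ \sumstar_{\chi\bmod q}|L(\hf+it_0,\chi)|^{2k}\prod_{j=1}^m\int_{I_j}|L(\hf+it,\chi)|^2dt
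\sim c_k(\log q)^{k^2+m}\int_{\mathbf I}\Sg(\bt)\,d\bt .
\end{equation}
More precisely,
\begin{equation}\label{eq:mainL1}
\int_{\mathbf I}\Big|\frac{\mathcal M(\bt)}{(\log q)^{k^2+m}}-c_k\Sg(\bt)\Big|\,d\bt=o\Big(\int_{\mathbf I}\Sg(\bt)\,d\bt\Big).
\end{equation}
\end{thm}

\begin{rem}
The moment \eqref{eq:main} has order $2k+2m$, which is arbitrarily large. No position of the intervals is excluded. An interval of length $h$ contains on average only $(\log q)^{o(1)}$ zeros.
\end{rem}

\begin{rem}
The theorem does not evaluate moments beyond the fourth in which all the factors are taken at one point. In particular, it does not give the constants $42$ and $24024$ for a single modulus, and it does not remove the short average from \cite{CL}. Our method does not reach these problems.
\end{rem}

The proof uses little about the family, and it also applies to the zeta function.

\begin{thm}\label{thm:zeta}
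Assume RH, and let $h=\exp((\log\log\log T)^3)/\log T$. As $T\to\infty$, uniformly for $h$-separated $t_0,I_1,\dots,I_m$, we have
$$
\frac1T\int_T^{2T}|\zeta(\hf+i\tau+it_0)|^{2k}\prod_{j=1}^m\Big(\int_{I_j}|\zeta(\hf+i\tau+it)|^2dt\Big)d\tau
\sim c_k(\log T)^{k^2+m}\int_{\mathbf I}\Sg(\bt)\,d\bt .
$$
The analogue of \eqref{eq:mainL1} also holds.
\end{thm}

Sections \ref{sec:prelim}--\ref{sec:conclusion} prove Theorem \ref{thm:main}. The changes needed for Theorem \ref{thm:zeta} are in Section \ref{sec:zeta}.

\subsection{A sketch of the proof}
Let $w(t)$ be the Euler product for $|L(\hf+it,\chi)|^2$ over the primes up to $y=q^{o(1)}$, normalized to have mean one. Our aim is to replace
$$
\int_I|L(\hf+it,\chi)|^2dt\qquad\text{by}\qquad \log q\int_Iw(t)\,dt ,
$$
one interval at a time. When this has been done $m$ times, what is left is at most a fourth moment with a short twist.

One would like to bound the difference of these two integrals in mean square. This requires only a fourth moment, and on GRH the other factors can be removed by Cauchy--Schwarz. However, for an interval of length one the mean square has order $(\log q)^3$, while the square of the mean has order $(\log q)^2$. The reason is that $|L|^2$ lies exactly at the critical point of multiplicative chaos.

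We therefore cut $I$ into blocks of length about $e^n/\log y$. The small primes are essentially constant on a block. Call $t$ \emph{light} if the remaining primes contribute much less than $e^n$ to $w(t)$. The light points of a block do have a small variance. When characters are weighted by $w(t)$, the logarithm of this contribution is approximately normal with mean $n$ and variance $2n$. So the light points carry half of the first moment. We repeat this with $r$ very different values of $n$. The points that are never light then carry a proportion $2^{-r}$ of the first moment, and we discard them using Harper's upper bound method.

Several ingredients come from earlier work. The link with critical chaos is due to Saksman and Webb \cite{SW} and Harper \cite{H2}. Conditioning characters on their values at small primes, through smooth weights, is taken from Harper \cite{H3}. Removing exceptional points before taking a second moment is a standard device in the theory of chaos \cite{Be}. Mean squares of random multiplicative sums are compared with shorter Euler products by Hardy \cite{Ha}, Gorodetsky and Wong \cite{GW}, and Harper, Soundararajan and Xu \cite{HSX}. Those comparisons concern typical behaviour, whereas we need one that holds on the rare characters that carry a moment. Finally, we shorten the approximate functional equation at the cost of an upper bound, as in \cite{S1} and \cite{CL}.

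\section{Notation and preliminary lemmas}\label{sec:prelim}

Fix $0<\kappa<1/10$ and an integer $r\ge1$, and let $q$ be large in terms of them. At the end we let $\kappa\to0$ and $r\to\infty$. Implied constants may depend on $m$ and $B$, but not on $\kappa$ or $r$ unless we say so. A quantity is \emph{negligible} if it is $O_{A,\kappa,r}((\log q)^{-A})$ for every $A$.

Put $\ell=\log\log q$ and $y=y_0=q^{1/\ell^{50}}$. Set
$$
\rho=\prod_{p\le y}\Big(1-\frac1p\Big),\qquad R=\rho\log q\asymp\ell^{50}.
$$
For $1\le\nu\le r$ let
$$
n_\nu=(\log\ell)^{2+\nu/(r+1)},\qquad \log y_\nu=e^{-n_\nu}\log y,\qquad \lambda=(\log\ell)^{1+1/(3r+3)},
$$
and let $n_0=0$. These choices ensure that, for every fixed $A$,
\begin{equation}\label{eq:params}
h\log y_r\to\infty,\qquad n_{\nu-1}=o(n_\nu),\qquad \lambda=o(\sqrt{n_1}),\qquad e^{-\lambda}=o(\ell^{-A}).
\end{equation}

Let $f$ be a completely multiplicative function. We write $\Av$ for the average as $f=\chi$ runs over the primitive characters modulo $q$. We write $\E$ for the expectation when the $f(p)$ are independent and uniform on the unit circle, and $\E_y$ for the conditional expectation given the $f(p)$ with $p\le y$. For $x\le y$ define
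$$
P_x(s)=-\sum_{p\le x}\log\Big(1-\frac{f(p)}{p^{1/2+s}}\Big),\qquad
w_x(t)=e^{2\tRe P_x(it)}\prod_{p\le x}\Big(1-\frac1p\Big),
$$
and put $P=P_y$ and $w=w_y$. The light points are detected by
$$
\varphi_\nu(t)=\frac1{1+e^{S_\nu(t)+\lambda}},\qquad\text{where}\quad S_\nu(t)=\log\frac{w(t)}{w_{y_\nu}(t)}-n_\nu .
$$

\begin{lemma}\label{lem:primes}
Let $2\le x<x'$, $0\le\sigma\le1$ and $\Delta\ll1$. If $|\Delta|\log x\ge1$, then
\begin{equation}\label{eq:osc}
\sum_{x<p\le x'}p^{-1-\sigma-i\Delta}\ll\frac1{|\Delta|\log x},
\end{equation}
and here $x'=\infty$ is allowed. In all cases,
\begin{equation}\label{eq:cos}
\sum_{x<p\le x'}\frac{1-\cos(\Delta\log p)}p=\log\frac{1+|\Delta|\log x'}{1+|\Delta|\log x}+O(1).
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from the prime number theorem by partial summation. In the second, the primes with $|\Delta|\log p\le1$ contribute $O(1)$. For the others we use \eqref{eq:osc} and Mertens' estimate.
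\end{proof}

\begin{lemma}\label{lem:model}
For $O(1)$ real numbers $u_j$, bounded real exponents $a_j$, and $x_j\le y$, we have
$$
\E\prod_jw_{x_j}(u_j)^{a_j}\asymp\exp\bigg(\sum_p\frac1p\Big(\Big|\sum_{j:\,x_j\ge p}a_jp^{-iu_j}\Big|^2-\sum_{j:\,x_j\ge p}a_j\Big)\bigg).
$$
\end{lemma}

\begin{proof}
The expectation is a product over primes. Each factor is $\asymp1$. By Taylor expansion, its logarithm is the term displayed plus $O(p^{-3/2})$.
\end{proof}

Such expectations are at least $(\log q)^{-O(1)}$, so they absorb negligible errors. We use this without comment.

By a \emph{polynomial} of length $N$ and height $H$ we mean an expression
$$
V=\sum_{ab\le N}\frac{c(a,b)}{\sqrt{ab}}f(a)\overline{f(b)},\qquad |c(a,b)|\le H .
$$
We call it \emph{short} if $N$ and $H$ are $q^{o(1)}$. We call it \emph{admissible} if
$$
N\le q^{2-\kappa},\qquad HN^{1/2}\le q^{1-\kappa/2},\qquad \Av|V|^2+\E|V|^2\le(\log q)^{O(1)} .
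$$

\begin{lemma}\label{lem:orth}
If $N<q^2$, then $\Av V=\E V+O(HN^{1/2}q^{-1}\log^2q)$.
\end{lemma}

\begin{proof}
The terms $a=b$ give $\E V$. If $a\not\equiv b\pmod q$, then $\Av\chi(a)\overline\chi(b)\ll1/q$, and we have $\sum_{ab\le N}(ab)^{-1/2}\ll N^{1/2}\log q$. The terms with $b=a+jq$ and $j\ge1$ contribute
$$
\ll H\sum_{aj\le N/q}(ajq)^{-1/2}\ll HN^{1/2}q^{-1}\log q .
$$
The remaining terms are symmetric to these.
\end{proof}

Let $\mathcal R$ be the rectangle $|\tRe s|\le2/\log y$, $|\tIm s|\le B+2$. Let $\G$ be the event that
$$
|P_{y_\nu}(s)|\le\ell^{10}\qquad\text{for all $s\in\mathcal R$ and $0\le\nu\le r$.}
$$
In the case of characters we also remove the quadratic character from $\G$. By Cauchy's estimate, on $\G$ we have
\begin{equation}\label{eq:deriv}
P'(s)\ll\ell^{10}\log y\qquad(|\tRe s|\le1/\log y,\ |\tIm s|\le B+1).
\end{equation}

\begin{lemma}\label{lem:good}
The complement of $\G$ has measure $O(e^{-\ell^{18}})$, for both $\Av$ and $\E$.
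\end{lemma}

\begin{proof}
On $\mathcal R$ we have $P_x(s)=Q(s)+O(\ell)$, where $Q(s)=\sum_{p\le x}f(p)p^{-1/2-s}$. Take $j=\lfloor\ell^{18}\rfloor$. For $\tRe s\ll1/\log y$ we have $\E|Q(s)|^{2j}\le j!\,(C\ell)^j$. The polynomial $|Q(s)|^{2j}$ is short, so Lemma \ref{lem:orth} gives a bound of the same form for $\Av$.

Cover $\mathcal R$ by $O(\log y)$ discs of radius $1/\log y$. By subharmonicity, the maximum of $|Q|^{2j}$ on a disc is at most four times its mean on the concentric disc of twice the radius. Markov's inequality shows that $\max_{\mathcal R}|Q|>\ell^{10}/2$ on a set of measure $\ll(4C/\ell)^j\log y$.
\end{proof}

A \emph{test function} is a product $F=c\,e^Z\Theta$ of the following kind. The constant $c$ is at most $(\log q)^{O(1)}$ in size. The exponent $Z$ is a linear combination, with bounded coefficients, of boundedly many $P_{y_\nu}(s)$ and $\overline{P_{y_\nu}(s)}$ with $s\in\mathcal R$. Finally, $\Theta$ is a product of boundedly many factors $\varphi_\nu(t)$ and $1-\varphi_\nu(t)$ with $|t|\le B$. These bounds, and the constants in the next proof, may depend on $r$.

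\begin{lemma}\label{lem:transfer}
If $V$ is admissible and $F$ is a test function, then
$$
\Av[\one VF],\qquad \E[\one VF],\qquad \E[VF]
$$
differ by negligible amounts.
\end{lemma}

\begin{proof}
First let $F=e^Z$, and allow the coefficients of $Z$ to be $O(K)$ with $1\le K\le\ell^2$. Then $Z$ is within $O(K\ell)$ of a linear form in the $f(p)$ and $\overline{f(p)}$. Since
\begin{equation}\label{eq:subg}
\E\exp\Big(2\tRe\sum_pz_pf(p)\Big)\le\exp\Big(\sum_p|z_p|^2\Big),
\end{equation}
we have $\E e^{4|Z|}\le e^{O(K^2\ell)}$.

Expand the logarithms in $Z$ and delete the prime powers above $y^{10}$. This changes $Z$ by $O(1/y)$. Let $\mathcal T$ be the Taylor polynomial of the exponential of degree $\lfloor\ell^{13}\rfloor$, evaluated at what remains. Then $\mathcal T$ is short. On $\G$ we have $Z\ll\ell^{12}$, and so $e^Z=\mathcal T+O(e^{-\ell^{13}})$ there.

We have $\E|\mathcal T|^4\le e^{O(\ell^5)}$, and the same bound holds for $\Av|\mathcal T|^4$ by Lemma \ref{lem:orth}. By H\"older's inequality and Lemma \ref{lem:good}, the complement of $\G$ contributes negligibly to $\Av[V\mathcal T]$, $\E[V\mathcal T]$ and $\E[Ve^Z]$. Lemma \ref{lem:orth} also gives $\Av[V\mathcal T]=\E[V\mathcal T]+O(q^{-\kappa/3})$. This proves the lemma for $F=e^Z$. In particular, $\Av[\one|e^Z|]\le(\log q)^{O(1)}$ when $Z$ has bounded coefficients.

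In general, multiply out $\Theta$ and insert for each $\varphi_\nu$ the formula
$$
\frac1{1+e^x}=\frac12\int_{-\infty}^\infty\frac{e^{(-1/2+iu)x}}{\cosh\pi u}\,du .
$$
Where all the variables $u$ are at most $\ell^2$ in size, the first case applies. The absolute value of the resulting exponential does not depend on these variables. Hence the remaining range contributes $\ll e^{-\ell^2}(\log q)^{O(1)}$, by Cauchy--Schwarz.
\end{proof}

We quote two consequences of GRH. The first is Soundararajan's inequality for Dirichlet $L$-functions \cite[Proposition 2.3]{Mu}. The second is a weak form of \cite[Theorem 1]{Sz}.

\begin{lemma}\label{lem:GRH}
Assume GRH. For primitive $\chi$, $|t|\le B+1$ and $2\le x\le q$,
\begin{equation}\label{eq:sound}
\log|L(\hf+it,\chi)|\le\tRe\sum_{2\le n\le x}\frac{\Lambda(n)\chi(n)}{n^{1/2+1/\log x+it}\log n}\frac{\log(x/n)}{\log x}+O\Big(\frac{\log q}{\log x}\Big).
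\end{equation}
For fixed $a>0$ and $|t|\le2q$,
\begin{equation}\label{eq:crude}
\Av|L(\hf+it,\chi)|^a\le(\log q)^{O_a(1)}.
\end{equation}
\end{lemma}

\section{A twisted upper bound}\label{sec:upper}

The contribution of the large primes to $|L|^2$ is measured by
$$
g(t)=\frac{|L(\hf+it,\chi)|^2}{w(t)\log q}.
$$
We show that, as far as upper bounds are concerned, $g$ is independent of the small primes. The proof follows Harper's method \cite{H1}.

\begin{prop}\label{prop:upper}
Assume GRH. Let $u$ run over $O(1)$ points of $[-B-1,B+1]$, with exponents $0\le a_u\ll1$, and put $\beta(p)=\sum_ua_up^{-iu}$. For any test function $F\ge0$ we have, up to a negligible error,
$$
\Av\Big[\one F\prod_ug(u)^{a_u}\Big]\ll\E[F]\,\exp\bigg(\sum_{y<p\le q}\frac{|\beta(p)|^2-\sum_ua_u}p\bigg).
$$
\end{prop}

\begin{proof}
Let $\chi\in\G$ and $y\le x\le q$, and apply \eqref{eq:sound} at $t=u$. Write $s=1/\log x+iu$. By \eqref{eq:deriv}, the powers of the primes $p\le y$ contribute the real part of
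$$
P(s)+\frac{P'(s)}{\log x}+O(1)=P(iu)+O\Big(\frac{\log q}{\log x}\Big).
$$
Since $\chi^2$ is not principal, GRH gives $\sum_{p\le z}\chi^2(p)\log p\ll z^{1/2}\log^2(qz)$. So the squares of the primes $p>y$ contribute $O(1)$. Their higher powers trivially contribute $O(1)$.

Put $\theta_j=e^j\ell^{-50}$ and $x_j=q^{\theta_j}$, so that $x_0=y$. Let $J$ be the largest index with $\theta_J\le\theta$, where $\theta>0$ is a small constant. For $1\le j\le l\le J$ define
$$
D_{j,l}=\tRe\sum_{x_{j-1}<p\le x_j}\frac{\beta(p)f(p)}{p^{1/2+1/\log x_l}}\frac{\log(x_l/p)}{\log x_l}.
$$
We have shown that, for $0\le n\le J$ and a constant $C$ independent of $\theta$,
\begin{equation}\label{eq:cut}
\prod_u(Rg(u))^{a_u}\le\exp\Big(\frac C{\theta_n}+2\sum_{j\le n}D_{j,n}\Big).
\end{equation}

Let $T_{j,l}$ be the Taylor polynomial of $e^{D_{j,l}}$ of degree $\lfloor20\theta_j^{-3/4}\rfloor$. If $|D_{j,l}|\le\theta_j^{-3/4}$, then $e^{D_{j,l}}=T_{j,l}\,(1+O(\exp(-\theta_j^{-3/4})))$. Given $\chi$, take the largest $n\le J$ such that $|D_{j,l}|\le\theta_j^{-3/4}$ for all $j\le n$ and all $l$. If $n<J$, then $|D_{n+1,l}|>\theta_{n+1}^{-3/4}$ for some $l$. Hence the left side of \eqref{eq:cut} is $O(\mathcal H)$, where
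$$
\mathcal H=\prod_{j\le J}T_{j,J}^2+\sum_{0\le n<l\le J}e^{C/\theta_n}\big(\theta_{n+1}^{3/4}D_{n+1,l}\big)^{2d_n}\prod_{j\le n}T_{j,n}^2,
\qquad d_n=\Big\lfloor\frac1{100\theta_{n+1}}\Big\rfloor .
$$
If $\theta$ is small, $\mathcal H$ has length at most $q^{1/20}$ and height at most $q^{1/10}$.

The odd moments of $D_{j,l}$ under $\E$ vanish. Comparing coefficients and using \eqref{eq:subg}, we find
$$
\E\,T_{j,l}^2\le\E\,e^{2D_{j,l}}\le\exp\Big(\sum_{x_{j-1}<p\le x_j}\frac{|\beta(p)|^2}p\Big).
$$
Also $\E D_{n+1,l}^{2d}\le(C'd)^d$. If $\theta$ is small enough, then
$$
(J-n)\,e^{C/\theta_n}\big(C'\theta_{n+1}^{1/2}\big)^{d_n}\le e^{-1/\theta_n}.
$$
By the independence of the blocks of primes,
$$
\E\,\mathcal H\ll\exp\Big(\sum_{y<p\le q}\frac{|\beta(p)|^2}p\Big).
$$
The same computation with Minkowski's inequality gives $\E\mathcal H^2\le\ell^{O(1)}$, and Lemma \ref{lem:orth} gives this bound for $\Av\mathcal H^2$. So $\mathcal H$ is admissible.

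Only primes above $y$ occur in $\mathcal H$. Lemma \ref{lem:transfer} therefore gives $\Av[\one F\mathcal H]=\E[F]\,\E[\mathcal H]$ up to a negligible error. Since $R\asymp\exp(\sum_{y<p\le q}1/p)$, the proposition follows.
\end{proof}

The following notation describes the factors of the moment that are held fixed. Let $u$ run over $O(1)$ points of $[-B,B]$ at mutual distances at least $h$. Let $0\le b_u\le a_u\ll1$, and put
\begin{equation}\label{eq:WG}
W=\prod_uw(u)^{a_u},\qquad G=\prod_ug(u)^{b_u},\qquad R_G=\prod_uR^{\,b_u^2-b_u}.
\end{equation}
We keep the notation $\beta(p)=\sum_ua_up^{-iu}$. A point $t\in[-B,B]$ is \emph{free} if its distance from every $u$ is at least $h$.

By \eqref{eq:osc}, cross terms between separated points contribute $O(1)$ to the sum in Proposition \ref{prop:upper}. Thus, for free $t$ and up to a negligible error,
\begin{equation}\label{eq:upper}
\Av\big[\one FG\,(1+g(t))\big]\ll R_G\,\E[F],\qquad \Av[\one FG^2]\le\ell^{O(1)}\,\E[F].
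\end{equation}

\section{Truncation}\label{sec:trunc}

In this section and the next, $k$ is $1$ or $2$. Fix an even probability density $\psi$ supported in $[-1,1]$ whose transform $\widehat\psi(z)=\int\psi(x)e^{zx}dx$ satisfies
$$
\widehat\psi(z)\ll\exp\big(|\tRe z|-|\tIm z|^{1/2}\big).
$$
For example, take the convolution of the uniform densities on $[-j^{-3/2}/3,\,j^{-3/2}/3]$ for $j\ge1$. Define
$$
K_k(s)=\frac2s\,q^{k(1-2\kappa)s}\,\widehat\psi(\kappa ks\log q)
$$
and, with $\tau_k$ the $k$-fold divisor function,
\begin{equation}\label{eq:U}
U_k(t)=\frac1{2\pi i}\int_{(1)}\sum_{a,b\ge1}\frac{\tau_k(a)\tau_k(b)f(a)\overline{f(b)}}{a^{1/2+s+it}\,b^{1/2+s-it}}\,K_k(s)\,ds .
\end{equation}
By Perron's formula, the integral attaches to the pair $(a,b)$ a weight in $[0,2]$ that vanishes for $ab\ge q^{k(1-\kappa)}$. So $U_k(t)$ is a real-valued polynomial of length $q^{k(1-\kappa)}$ and height $q^{o(1)}$.

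\begin{lemma}\label{lem:afe}
Let $\chi$ be primitive and $|t|\le B$. Writing $v=x/(\kappa k\log q)$, we have
$$
|L(\hf+it,\chi)|^{2k}-U_k(t)\ll\int_{-\infty}^\infty e^{-|x|^{1/2}}\big|L(\hf+it+iv,\chi)L(\hf+it-iv,\chi)\big|^k\,dx .
$$
\end{lemma}

\begin{proof}
Let $\chi(-1)=(-1)^{\mathfrak a}$ with $\mathfrak a\in\{0,1\}$, and put
$$
\gamma(s)=\pi^{-s}\,\frac{\Gamma\big(\frac{1/2+\mathfrak a+s+it}2\big)\Gamma\big(\frac{1/2+\mathfrak a+s-it}2\big)}{\big|\Gamma\big(\frac{1/2+\mathfrak a+it}2\big)\big|^2},
$$
$$
\mathcal L(s)=L(\hf+s+it,\chi)L(\hf+s-it,\overline\chi).
$$
By the functional equation, $q^s\gamma(s)\mathcal L(s)$ is entire and even. Hence
$$
|L(\hf+it,\chi)|^{2k}=\frac1{\pi i}\int_{(1)}\big(q^s\gamma(s)\mathcal L(s)\big)^k\,\widehat\psi(\kappa ks\log q)\,\frac{ds}s .
$$
Subtract \eqref{eq:U}. The pole at $s=0$ cancels, and we move the contour to $s=iv$. There $\gamma(iv)^k=1+O(|v|)$, so that
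$$
\big|q^{ikv}\gamma(iv)^k-q^{ik(1-2\kappa)v}\big|\ll\kappa|v|\log q .
$$
The lemma follows on changing variables.
\end{proof}

By this lemma and \eqref{eq:crude}, with the trivial bound for $L$ when $|v|>q$, we have $\Av|U_k(t)|^4\le(\log q)^{O(1)}$. Also $\E|U_k(t)|^4\ll\sum_{n\le q^8}\tau_8(n)^2/n$. Therefore
\begin{equation}\label{eq:adm}
U_1(t),\quad U_2(t)\quad\text{and}\quad U_1(t)U_1(t')\quad\text{are admissible.}
\end{equation}

\begin{prop}\label{prop:trunc}
Assume GRH. With the notation \eqref{eq:WG}, for free $t$ we have
$$
\Av\Big[\one WG\,\big||L(\hf+it,\chi)|^{2k}-U_k(t)\big|\Big]\ll\kappa^{1/2}R_GR^{k^2-k}(\log q)^k\,\E[Ww(t)^k].
$$
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:afe}. The range $|x|>\ell^3$ is negligible, by Cauchy--Schwarz, \eqref{eq:upper} and \eqref{eq:crude}, again with the trivial bound when $|v|>q$.

Let $|x|\le\ell^3$. On $\G$ we have $w(t\pm v)\asymp w(t)$ by \eqref{eq:deriv}. So the product of $L$-values in Lemma \ref{lem:afe} is
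$$
\ll(w(t)\log q)^k\,g(t+v)^{k/2}g(t-v)^{k/2}.
$$
We use Proposition \ref{prop:upper} with $F=Ww(t)^k$. The cross terms between $t\pm v$ and the points $u$ contribute $O(1)$ to the sum over primes. Since $|v|\log y\le1$, formula \eqref{eq:cos} shows that the two points $t\pm v$ contribute
$$
\sum_{y<p\le q}\frac{k^2\cos^2(v\log p)-k}p=(k^2-k)\log R-\frac{k^2}2\log(1+|v|\log q)+O(1).
$$
It remains to note that $\int e^{-|x|^{1/2}}(1+|x|/\kappa)^{-1/2}dx\ll\kappa^{1/2}$.
\end{proof}

\section{Splitting off the Euler product}\label{sec:split}

We now compute the mean and the covariance of the truncated sums when the small primes are held fixed. Put
$$
\mathcal E(s,t)=\exp\Big(P(s+it)+\overline{P(\overline s+it)}\Big),\qquad
Z_k(z)=\prod_{p>y}\sum_{j\ge0}\frac{\tau_k(p^j)^2}{p^{j(1+z)}} .
$$
Thus $Z_1(z)=\zeta(1+z)\prod_{p\le y}(1-p^{-1-z})$ and $Z_2(z)=Z_1(z)^4/Z_1(1+2z)$. Let $\mathcal C$ be the segment $\tRe s=1/\log q$, $|\tIm s|\le\ell^3/\log q$, and define the real-valued functions
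$$
M_k(t)=\frac1{2\pi i}\int_{\mathcal C}\mathcal E(s,t)^kZ_k(2s)K_k(s)\,ds,\qquad X(t)=U_1(t)-M_1(t).
$$
These make sense for characters as well as for random $f$. Note that $M_k(t)$ is an integral of test functions.

\begin{lemma}\label{lem:cond}
Let $|t|,|t'|\le B$.

\textup{(i)} On $\G$ we have $M_k(t)=(c_k+O(\kappa))\,R^{k^2-k}\,(w(t)\log q)^k$.

\textup{(ii)} The difference $\E_yU_k(t)-M_k(t)$ has negligible $L^4$ norm with respect to $\E$.

\textup{(iii)} Up to a term with negligible $L^2$ norm with respect to $\E$, on $\G$ we have
$$
\E_y[X(t)X(t')]\ll_\kappa\frac{\ell^{100}(\log q)^2\,w(t)w(t')}{1+|t-t'|\log y}.
$$
\end{lemma}

\begin{proof}
On the line $\tRe s=1/\log q$ we have $\int|K_k(s)|\,|ds|\ll_\kappa1$, and the part of this integral outside $\mathcal C$ is negligible. For $s\in\mathcal C$, on $\G$, the bound \eqref{eq:deriv} and Mertens' estimate give
\begin{equation}\label{eq:local}
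\mathcal E(s,t)=\frac{w(t)}\rho\big(1+O(\ell^{-37})\big),\qquad Z_k(2s)=\Big(\frac\rho{2s}\Big)^{k^2}\big(1+O(\ell^{-37})\big).
\end{equation}
Over the whole line,
$$
\frac1{2\pi i}\int\frac{K_k(s)}{(2s)^{k^2}}\,ds=\frac2{(k^2)!}\int\psi(x)\Big(\frac{k(1-2\kappa+\kappa x)\log q}2\Big)^{k^2}dx .
$$
This is $(c_k+O(\kappa))(\log q)^{k^2}$, which proves (i).

Now apply $\E_y$ under the integral in \eqref{eq:U}. The double series becomes $\mathcal E(s,t)^kZ_k(2s)$, and we may move the contour to $\tRe s=1/\log q$. On that line, $Z_k(2s)$ and every fixed moment of $\mathcal E(s,t)$ are at most $(\log q)^{O(1)}$ in size. This proves (ii).

For (iii), write $\Delta=t-t'$. We multiply two copies of \eqref{eq:U} and apply $\E_y$. The primes above $y$ are evaluated by Ramanujan's formula for $\sum_n\sigma_a(n)\sigma_b(n)n^{-z}$. We find that the conditional covariance of $U_1(t)$ and $U_1(t')$ is
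$$
\frac1{(2\pi i)^2}\iint\mathcal E(s,t)\mathcal E(s',t')Z_1(2s)Z_1(2s')\big(\mathcal Z-1\big)K_1(s)K_1(s')\,ds\,ds',
$$
where
$$
\mathcal Z=\frac{Z_1(s+s'+i\Delta)\,Z_1(s+s'-i\Delta)}{Z_1(1+2s+2s')}.
$$
As before, both contours may be replaced by $\mathcal C$. There $\mathcal Z\ll Z_1(2/\log q)^2\ll\ell^{100}$. If $|\Delta|\log y\ge1$, then $\mathcal Z-1\ll1/(|\Delta|\log y)$ by \eqref{eq:osc}. Now (iii) follows from \eqref{eq:local} and (ii).
\end{proof}

The next proposition is the main step of the proof.

\begin{prop}\label{prop:key}
Assume GRH, and keep the notation \eqref{eq:WG}. Let $I$ be an interval of free points of length at least $h$, and let $\sigma:I\to[-1,1]$ be measurable. Then
\begin{multline*}
\Av\bigg[\one WG\,\Big|\int_I\sigma(t)\big(|L(\hf+it,\chi)|^2-w(t)\log q\big)dt\Big|\bigg]\\
\ll(\kappa^{1/2}+2^{-r})\,R_G\log q\int_I\E[Ww(t)]\,dt .
\end{multline*}
\end{prop}

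To prove it, we sort the points by the first scale at which they are light. Put
$$
\Phi_\nu=\varphi_\nu\prod_{\mu<\nu}(1-\varphi_\mu),\qquad \Psi=\prod_{\nu\le r}(1-\varphi_\nu),
$$
so that $\Phi_1+\dots+\Phi_r+\Psi=1$. Suppressing the variable $t$, we have
\begin{equation}\label{eq:split}
|L|^2-w\log q=(|L|^2-U_1)(1-\Psi)+(M_1-w\log q)+(|L|^2-M_1)\Psi+\sum_{\nu\le r}X\Phi_\nu .
\end{equation}
The first term is acceptable by Proposition \ref{prop:trunc}. The second is $O(\kappa w\log q)$ on $\G$ by Lemma \ref{lem:cond}(i), so it is acceptable by \eqref{eq:upper}. The next two sections treat the other terms.

\section{The heavy points: the term with $\Psi$}\label{sec:heavy}

On $\G$ the third term of \eqref{eq:split} is $O((1+g)w\Psi\log q)$. By \eqref{eq:upper}, it contributes
$$
\ll R_G\log q\int_I\E[Ww(t)\Psi(t)]\,dt ,
$$
up to a negligible error. The following lemma shows that this is acceptable.

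\begin{lemma}\label{lem:clt}
Uniformly for free $t$, we have $\E[Ww(t)\Psi(t)]=(2^{-r}+o(1))\,\E[Ww(t)]$.
\end{lemma}

\begin{proof}
Consider the probability measure with density $Ww(t)/\E[Ww(t)]$ with respect to $\E$. Under it the $f(p)$ remain independent. For $p\le y$, the density of $f(p)$ on the unit circle is
$$
1+\frac{2\tRe\big((\beta(p)+p^{-it})f(p)\big)}{\sqrt p}+O\Big(\frac1p\Big).
$$
With $z=f(p)p^{-it}$, the contribution of $p$ to $\log w(t)$ is
$$
\xi_p=\frac{2\tRe z}{\sqrt p}+\frac{\tRe(z^2)-1}p+O(p^{-3/2}).
$$
So $\xi_p$ has mean $(1+2\tRe(\beta(p)p^{it}))/p+O(p^{-3/2})$ and variance $2/p+O(p^{-3/2})$.

Since $t$ is free and $h\log y_r\to\infty$, the terms involving $\beta$ sum to $O(1)$ over any interval of primes above $y_r$, by \eqref{eq:osc}. Hence the $r$ independent sums $\sum_{y_\nu<p\le y_{\nu-1}}\xi_p$ have means $n_\nu-n_{\nu-1}+O(1)$ and variances $2(n_\nu-n_{\nu-1})+O(1)$. By the Berry--Esseen theorem, they are asymptotically normal, uniformly in $t$ and $W$.

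As $n_{\nu-1}=o(n_\nu)$, the vector $(S_\nu(t)/\sqrt{2n_\nu})_{\nu\le r}$ converges in law to $r$ independent standard normal variables. The factor $1-\varphi_\nu(t)$ is within $e^{-\lambda}$ of the indicator of $S_\nu(t)>0$, unless $|S_\nu(t)|\le2\lambda$. This last event has probability $o(1)$ by \eqref{eq:params}. So the mean of $\Psi(t)$ tends to $2^{-r}$.
\end{proof}

\section{The light points: bounding the variance}\label{sec:light}

Fix $1\le\nu\le r$. By \eqref{eq:params}, we can divide $I$ into intervals $J$ with $1\le|J|\log y_\nu\le2$. Choose a point $t_J\in J$, and put
$$
D=w_{y_\nu}(t_J),\qquad Y=\int_J\sigma(t)X(t)\Phi_\nu(t)\,dt .
$$

\begin{lemma}\label{lem:block}
For $t,t'\in J$ we have $\E[Ww(t)]\asymp\E[WD]$ and
$$
\E\Big[\frac WD\big(w(t)w(t')w_{y_\nu}(t)w_{y_\nu}(t')\big)^{1/2}\Big]\asymp\frac{\E[WD]}{(1+|t-t'|\log y)^{1/2}} .
$$
\end{lemma}

\begin{proof}
We compare the sums over primes given by Lemma \ref{lem:model}. For $p\le y_\nu$, replacing $t$ and $t'$ by $t_J$ changes these sums by
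$$
\ll|J|\sum_{p\le y_\nu}\frac{\log p}p\ll1 .
$$
After this replacement, the primes $p\le y_\nu$ contribute equally to all three expectations.

For $y_\nu<p\le y$, the cross terms with $\beta(p)$ sum to $O(1)$ by \eqref{eq:osc}. This proves the first claim. In the second there remains
$$
\sum_{y_\nu<p\le y}\frac1p\Big(\frac{|p^{-it}+p^{-it'}|^2}4-1\Big)=-\frac12\log(1+|t-t'|\log y)+O(1),
$$
where we have used \eqref{eq:cos}.
\end{proof}

\begin{lemma}\label{lem:var}
We have $\Av[\one WY^2/D]\ll_{\kappa,r}\ell^{100}e^{-\lambda}\,(|J|\log q)^2\,\E[WD]$.
\end{lemma}

\begin{proof}
Expand $Y^2$ as a double integral over $t,t'\in J$, and write $X=U_1-M_1$. By \eqref{eq:adm} and Lemma \ref{lem:transfer}, we may replace $\Av$ by $\E$ in
$$
\Av\Big[\one\frac WD\,\Phi_\nu(t)\Phi_\nu(t')X(t)X(t')\Big]
$$
with a negligible error. All the factors other than $X(t)X(t')$ depend only on the primes up to $y$, so Lemma \ref{lem:cond}(iii) applies. Moreover,
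$$
\Phi_\nu(t)\le\varphi_\nu(t)\le e^{-(S_\nu(t)+\lambda)/2}=e^{(n_\nu-\lambda)/2}\Big(\frac{w_{y_\nu}(t)}{w(t)}\Big)^{1/2}.
$$
By Lemma \ref{lem:block}, the average above is therefore
$$
\ll_{\kappa,r}\frac{\ell^{100}e^{n_\nu-\lambda}(\log q)^2\,\E[WD]}{(1+|t-t'|\log y)^{3/2}} .
$$
Finally,
$$
\int_J\int_J\frac{dt\,dt'}{(1+|t-t'|\log y)^{3/2}}\ll\frac{|J|}{\log y}\le e^{-n_\nu}|J|^2 ,
$$
and the lemma follows.
\end{proof}

By Cauchy--Schwarz, \eqref{eq:upper} and the last two lemmas,
\begin{align*}
\Av[\one WG|Y|]&\le\big(\Av[\one WDG^2]\big)^{1/2}\big(\Av[\one WY^2/D]\big)^{1/2}\\
&\ll_{\kappa,r}\ell^{O(1)}e^{-\lambda/2}\log q\int_J\E[Ww(t)]\,dt .
\end{align*}
We sum this over $J$ and $\nu$. Since $R_G\ge\ell^{-O(1)}$, we see from \eqref{eq:params} that the last term of \eqref{eq:split} contributes $o(R_G\log q\int_I\E[Ww(t)]\,dt)$. This completes the proof of Proposition \ref{prop:key}.

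\section{Conclusion of the proof of Theorem \ref{thm:main}}\label{sec:conclusion}

Let $k\in\{0,1,2\}$ be as in the theorem. Put
$$
\Omega=w(t_0)^k\prod_{j=1}^mw(t_j),\qquad \mathcal N(\bt)=(\log q)^{k+m}R^{k^2-k}\,\E[\Omega],
$$
and for $0\le j\le m$ let
$$
\mathcal M_j(\bt)=(\log q)^{k+m}\Av\Big[\one\,\Omega\,g(t_0)^k\prod_{l>j}g(t_l)\Big].
$$
The difference $\mathcal M-\mathcal M_0$ is the contribution of the characters outside $\G$. It is negligible by Lemma \ref{lem:good}, \eqref{eq:crude} and H\"older's inequality.

Let $1\le j\le m$, and fix all the variables except $t_j$. Apply Proposition \ref{prop:key} with $I=I_j$, $W=\Omega/w(t_j)$ and $G=g(t_0)^k\prod_{l>j}g(t_l)$, so that $R_G=R^{k^2-k}$. Take $\sigma(t_j)$ to be the sign of $\mathcal M_{j-1}(\bt)-\mathcal M_j(\bt)$. Integrating over the other variables, we obtain
\begin{equation}\label{eq:telescope}
\int_{\mathbf I}|\mathcal M_{j-1}(\bt)-\mathcal M_j(\bt)|\,d\bt\ll(\kappa^{1/2}+2^{-r})\int_{\mathbf I}\mathcal N(\bt)\,d\bt .
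\end{equation}

Next we claim that
\begin{equation}\label{eq:last}
\mathcal M_m(\bt)=(c_k+O(\kappa^{1/2}))\,\mathcal N(\bt).
\end{equation}
For $k=0$ this follows from Lemma \ref{lem:transfer}. For $k\ge1$, take $W=\prod_{j\ge1}w(t_j)$ and $G=1$, so that
$$
\mathcal M_m(\bt)=(\log q)^m\Av\big[\one W\,|L(\hf+it_0,\chi)|^{2k}\big].
$$
By Proposition \ref{prop:trunc}, we may replace $|L|^{2k}$ by $U_k(t_0)$ with an error $O(\kappa^{1/2}\mathcal N(\bt))$. By Lemmas \ref{lem:transfer} and \ref{lem:cond}(ii), $\Av[\one WU_k(t_0)]$ differs negligibly from $\E[\one WM_k(t_0)]$. Lemma \ref{lem:cond}(i) now gives \eqref{eq:last}, because $\E[\one\Omega]$ differs negligibly from $\E[\Omega]$.

It remains to identify $\mathcal N$. From the definitions,
\begin{align*}
\frac{\mathcal N(\bt)}{(\log q)^{k^2+m}}&=\rho^{k^2+m}\prod_{p\le y}\int_0^1\prod_{j=0}^m\Big|1-\frac{e(\theta)}{p^{1/2+it_j}}\Big|^{-2k_j}d\theta\\
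&=\prod_{p\le y}\bigg(A_p(\bt)\prod_{j<l}\Big|1-\frac1{p^{1+it_j-it_l}}\Big|^{-2k_jk_l}\bigg).
\end{align*}
Since $h\log y\to\infty$, the estimate \eqref{eq:osc} shows that this is $(1+o(1))\Sg(\bt)$, uniformly on $\mathbf I$.

Combining this with \eqref{eq:telescope} and \eqref{eq:last}, we find that the left side of \eqref{eq:mainL1} is
$$
\ll(\kappa^{1/2}+2^{-r})\int_{\mathbf I}\Sg(\bt)\,d\bt
$$
for all $q$ large in terms of $\kappa$ and $r$. The implied constant does not depend on $\kappa$ or $r$, and these were arbitrary. This proves \eqref{eq:mainL1}, and \eqref{eq:main} follows. \qed

\section{Moments of the Riemann zeta function}\label{sec:zeta}

To prove Theorem \ref{thm:zeta}, replace $q$ by $T$, $\chi(n)$ by $n^{-i\tau}$, and $L(s,\chi)$ by $\zeta(s+i\tau)$. Let $\Av$ be the mean over $T\le\tau\le2T$. The random model is unchanged. Properties of the family were used in exactly four places, which we now check.

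\emph{Lemma \ref{lem:orth}.} For $a\ne b$ we have $\Av(b/a)^{i\tau}\ll1/(T|\log(a/b)|)$. Also
$$
\sum_{\substack{ab\le N\\ a\ne b}}\frac1{\sqrt{ab}\,|\log(a/b)|}\ll N^{1/2}\log^2(2N).
$$
So the lemma holds as stated.

\emph{Lemma \ref{lem:GRH}.} On RH, the analogues of \eqref{eq:sound} and \eqref{eq:crude} follow from the Proposition and Corollary A of \cite{S2}.

\emph{The squares of primes in Proposition \ref{prop:upper}.} On RH, for $z\le T$ and bounded $u$,
$$
\sum_{p\le z}p^{-2i(\tau+u)}\log p\ll\frac zT+z^{1/2}\log^2T .
$$
So the squares of the primes above $y$ again contribute $O(1)$. Nothing has to be removed from $\G$ in place of the quadratic character.

\emph{Lemma \ref{lem:afe}.} With $\tau'=\tau+t$, take
$$
\gamma(s)=(\pi T)^{-s}\,\frac{\Gamma\big(\frac{1/2+s+i\tau'}2\big)\Gamma\big(\frac{1/2+s-i\tau'}2\big)}{\big|\Gamma\big(\frac{1/2+i\tau'}2\big)\big|^2}.
$$
The function $T^s\gamma(s)\zeta(\hf+s+i\tau')\zeta(\hf+s-i\tau')$ is even, and its poles have $|\tIm s|=\tau'$. Away from the poles, the integrands are bounded in vertical strips by $|\widehat\psi(\kappa ks\log T)|$ times a power of $T+|s|$. Hence these poles, and the range $|v|>T/2$, contribute $O(T^{-100})$. For $|v|\le T/2$, Stirling's formula gives $\gamma(iv)\ll1$ and $\gamma(iv)=1+O(|v|)$. So Lemma \ref{lem:afe} holds with an additional term $O(T^{-100})$, whose contribution is negligible.

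The rest of the argument is unchanged, and Theorem \ref{thm:zeta} follows. \qed

\end{document}
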